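\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Projections and sections in Heisenberg groups]{Hausdorff dimension of vertical projections and horizontal sections in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Marstrand's projection theorem for the vertical projections $P_V$ of the Heisenberg group $\Hn$, for all $n\geq 1$ and horizontal subgroups of any dimension $1\leq m\leq n$. If $A\subset\Hn$ is a Borel set, then $\dim P_V(A)\geq\min\{\dim A,2n+2-m\}$ for almost all $V$, and $P_V(A)$ has positive measure for almost all $V$ when $\dim A>2n+2-m$. For $n=1$ this was conjectured by Balogh, Durand-Cartagena, F\"assler, Mattila and Tyson. We also find the generic dimension of the sections of an $s$-set with horizontal $m$-planes. The proofs are based on the rescaling method of \cite{M3}.
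\end{abstract}

\maketitle

\section{Introduction}

Let $\Hn=\C^n\times\R$ be the Heisenberg group, with the product
$$(z,t)(w,u)=\big(z+w,\,t+u+\tfrac12\omega(z,w)\big),\qquad \omega(z,w)=(iz)\cdot w,$$
where the dot is the inner product of $\R^{2n}$. We use the Kor\'anyi metric $d(p,q)=\|q^{-1}p\|$, where $\|(z,t)\|=(|z|^4+16t^2)^{1/4}$. The Hausdorff measures $\cH^s$ and the Hausdorff dimension $\dim$ refer to this metric.

Fix an integer $1\leq m\leq n$ and put
$$k=2n-m.$$
Let $G$ be the space of real $m$-dimensional subspaces of $\C^n$ on which $\omega$ vanishes, and let $\gamma$ be the $U(n)$ invariant probability measure on $G$. Each $V\in G$ gives a horizontal subgroup $\V=V\times\{0\}$ and a vertical subgroup $\V^\perp=V^\perp\times\R$. The latter has Hausdorff dimension $k+2$, and its Haar measure is the Lebesgue measure $\cL^{k+1}$. Every $p\in\Hn$ factors uniquely as $p=vh$ with $v\in\V^\perp$ and $h\in\V$. The vertical projection of $p$ is $P_V(p)=v$. If $\pi_V$ denotes the orthogonal projection onto $V$, then
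$$P_V(z,t)=\big(\pi_{V^\perp}z,\ t+\tfrac12\omega(\pi_Vz,z)\big).$$
The level sets of $P_V$ are the horizontal $m$-planes $p\V$.

The main results are the following.

\begin{thm}\label{proj}
For any Borel set $A\subset\Hn$,
\begin{equation}\label{main}
\dim P_V(A)\geq\min\{\dim A,\,2n+2-m\}\quad\text{for $\gamma$ almost all }V\in G.
\end{equation}
If $\dim A>2n+2-m$, then $\cL^{k+1}(P_V(A))>0$ for $\gamma$ almost all $V\in G$.
\end{thm}

\begin{thm}\label{sect}
Suppose that $s>2n+2-m$ and that $A\subset\Hn$ is an $\cH^s$ measurable set of positive and finite $\cH^s$ measure. Then $\gamma$ almost every $V\in G$ satisfies
\begin{equation}\label{s1}
\dim A\cap p\V=s-(2n+2-m)\quad\text{for $\cH^s$ almost all }p\in A,
\end{equation}
and
\begin{equation}\label{s2}
\cL^{k+1}(\{v\in\V^\perp:\dim A\cap v\V=s-(2n+2-m)\})>0.
\end{equation}
\end{thm}

The bound \eqref{main} is sharp for all values of $\dim A$, see Section \ref{comments}.

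For $n=1$ Theorem \ref{proj} is the conjecture made in \cite{BDFMT}, where the case $\dim A\leq1$ was proved. Partial results followed in \cite{FH} and \cite{H1}. F\"assler and Orponen \cite{FO} proved \eqref{main} for $\dim A\in[0,2]\cup\{3\}$, and they obtained the lower bound $\max\{2,2\dim A-3\}$ in between. Harris \cite{H2} proved the positive measure statement, and the case $n=1$ of Theorem \ref{sect}, by means of an $L^{3/2}$ estimate. For $2<\dim A<3$ he later obtained the conjectured bound for the packing dimension of the projections, and a weaker bound for their Hausdorff dimension, see \cite{H3}. As far as I know, the conjecture has remained open in this range.

For $n\geq 2$ these projections were studied in \cite{BFMT}. That paper contains \eqref{main} for $\dim A\leq1$, weaker bounds for larger sets, and a section theorem for the cosets of the vertical subgroups. I am not aware of an earlier proof of either of the above theorems for any $n\geq2$. None of the results just recalled is used below.

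Our method comes from Mattila's paper \cite{M3}, which builds on \cite{M2} and on an argument of \cite{H2}. Suppose that an estimate holds uniformly for the Frostman measures on the unit ball and that its right hand side is proportional to the total mass. Then it can be applied to the blow-ups of a measure in all balls of a given radius, and the results can be added up with no assumption on lower densities. In \cite{M3} this converts $L^p$ bounds for orthogonal projections into section theorems.

We use this idea three times. With Heisenberg dilations it turns a Falconer type estimate into an incidence bound at all scales, Lemma \ref{J}, which gives an $L^2$ estimate for the projections, Theorem \ref{L2}. A second application gives Theorem \ref{sect}. To prove \eqref{main} we must count the pairs of points whose projections are $\delta$-close. For pairs at Euclidean distance much larger than $\delta$ this follows from Lemma \ref{J} and transversality. The other pairs are easy to count when $n\geq 2$. When $n=1$ we handle them by a third application of the method, now with Euclidean dilations.

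The proof also gives the exact generic dimension of $P_V(A)$ for sets of Euclidean dimension at most $2n-m$, see Theorem \ref{exact}.

\section{Preliminaries}\label{prel}

Closed balls in the metric $d$ are denoted by $B(p,r)$. Euclidean distance, balls and Hausdorff dimension are denoted by $|p-q|$, $B_E(p,r)$ and $\dim_E$. We write $|\mu|$ for the total mass of a measure, $\mu|_B$ for its restriction, $f_\sharp\mu$ for its image, and $\widehat\mu(\xi)=\int e^{-2\pi i\xi\cdot x}\,d\mu(x)$ for its Euclidean Fourier transform. An absolutely continuous measure is not distinguished from its density. The constants in $\lesssim$ may depend on $n$ and on the fixed exponents. In Section \ref{sections} the estimates for $\mu\in\cF_s$ are uniform in $\mu$.

For two points $p=(z,t)$ and $q=(w,u)$ we always use the notation
$$q^{-1}p=(\zeta,\tau),\qquad \zeta=z-w,\quad \tau=t-u-\tfrac12\omega(w,z),\quad z_*=\tfrac12(z+w).$$
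We have $P_V(q)^{-1}P_V(p)=(\pi_Vw,0)(\zeta,\tau)(-\pi_Vz,0)$. Multiplying out and using $\omega=0$ on $V$, we get
\begin{equation}\label{diff}
\begin{split}
&P_V(q)^{-1}P_V(p)=(\pi_{V^\perp}\zeta,\tau_V),\\
&\tau_V=\tau+\omega(\pi_Vz_*,\zeta)=\tau+\omega(\pi_Vz_*,\pi_{V^\perp}\zeta).
\end{split}
\end{equation}
Since $\omega(w,z)=\omega(w,\zeta)$, on bounded sets
\begin{equation}\label{eucl}
|p-q|\approx|\zeta|+|\tau|.
\end{equation}

Let $\cF_s$ be the set of Borel measures $\mu$ with $\spt\mu\subset B(0,1)$ and $\mu(B(p,r))\leq r^s$ for all $p$ and $r$. Frostman's lemma holds in $\Hn$, see \cite{Ho}: a Borel set of dimension greater than $s$ contains the compact support of a non-zero measure with this growth condition. The dilations $D_r(z,t)=(rz,r^2t)$ commute with $P_V$, so we may always assume that such a measure belongs to $\cF_s$.

Fix $p$ and let $h\geq r^2$. The set $\{q:|\zeta|\leq r,|\tau|\leq h\}$ is contained in $B(p,3\sqrt h)$. It is also covered by $\lesssim h/r^2$ of the balls $B(p(0,jr^2),2r)$, $j\in\mathbb Z$. Hence for $\mu\in\cF_s$,
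\begin{equation}\label{box}
\mu(\{q:|\zeta|\leq r,\ |\tau|\leq h\})\lesssim\min\{h^{s/2},hr^{s-2}\},\qquad h\geq r^2,
\end{equation}
and then by \eqref{eucl},
\begin{equation}\label{EF}
\mu(B_E(p,r))\lesssim\min\{r^{s/2},r^{s-1}\},\qquad 0<r\leq1.
\end{equation}

For $\mu\in\cF_s$ we define the blow-ups
$$\mu_{a,r}=r^{-s}T_{a,r\sharp}(\mu|_{B(a,r)}),\qquad T_{a,r}(p)=D_{1/r}(a^{-1}p).$$
Then $\mu_{a,r}\in\cF_s$ and $|\mu_{a,r}|=r^{-s}\mu(B(a,r))$. By an \emph{$r$-cover} we mean the family of balls $B(a_j,2r)$, where $\{a_j\}$ is a maximal $r$-separated subset of $\spt\mu$. These balls have bounded overlap, and any two points of $\spt\mu$ at distance at most $r$ lie in one of them.

Write $a^{-1}=v_0h_0$ with $v_0\in\V^\perp$ and $h_0=(b,0)\in\V$. Then $P_V(a^{-1}p)=v_0h_0P_V(p)h_0^{-1}$, and $h_0(w,u)h_0^{-1}=(w,u+\omega(b,w))$. It follows that $P_V\circ T_{a,r}=S\circ P_V$, where $S$ is an affine map of $\V^\perp$ with determinant $r^{-k-2}$. This fact is well known, cf.\ \cite{FS}. It gives
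\begin{equation}\label{ball}
\cL^{k+1}(P_V(B(a,r)))=cr^{k+2}
\end{equation}
and
\begin{equation}\label{scal}
\|P_{V\sharp}(\mu|_{B(a,r)})\|_2^2=r^{2s-k-2}\|P_{V\sharp}\mu_{a,r}\|_2^2.
\end{equation}

Finally, let $\nu$ be a finite measure on $\R^N$, let $R\geq1$, and suppose that $\nu(B_E(x,1/R))\leq KR^{-N}$ for all $x$. Then for $1\leq\ell<\infty$,
\begin{equation}\label{four}
\int_{|\xi|\leq R}|\widehat\nu(\xi)|^2\,d\xi\lesssim K|\nu|,\qquad \int|F|^\ell\,d\nu\lesssim K\|F\|_\ell^\ell,
\end{equation}
whenever $\widehat F$ is supported in $B_E(0,CR)$. To see this, take a Schwartz function $\phi$ with $\widehat\phi=1$ on $B_E(0,C+1)$ and put $\phi_R(x)=R^N\phi(Rx)$. Then $\nu*|\phi_R|\lesssim K$. The first inequality follows from Plancherel's theorem, and the second from $|F|^\ell\lesssim|F|^\ell*|\phi_R|$.

\section{Dimension of horizontal sections}\label{sections}

We begin by counting the pairs $(p,q)$ for which $q$ is close to the horizontal hyperplane through $p$. The first lemma is a Falconer type estimate of the kind proved in \cite{EIT}. We need the factor $|\mu|$, so we include the proof.

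\begin{lem}\label{slab}
Let $\beta\leq1$ and $\beta<s-n-1$. For $\mu\in\cF_s$ and $0<h\leq1$,
$$\mu\times\mu(\{(p,q):|\tau|\leq h\})\lesssim h^\beta|\mu|.$$
\end{lem}

\begin{proof}
Let $\psi\geq0$ be a Schwartz function on $\R$ such that $\psi\geq1$ on $[-1,1]$ and $\widehat\psi$ has compact support. Write $\widehat\psi(h\lambda)=\sum_Rb_R(\lambda)$, where $R=1,2,4,\dots$ and $R\lesssim1/h$. Here $|b_R|\lesssim1$, $b_1$ is supported in $[-2,2]$, and the other $b_R$ are supported where $|\lambda|\approx R$. By Fourier inversion,
$$\iint\psi(\tau/h)\,d\mu(p)\,d\mu(q)=h\sum_R\int G_R\,d\mu,$$
where
\begin{align*}
G_R(w,u)&=\iint b_R(\lambda)e^{2\pi i\lambda\tau}\,d\mu(p)\,d\lambda\\
&=\int b_R(\lambda)\,\widehat\mu(\tfrac12\lambda iw,-\lambda)\,e^{-2\pi i\lambda u}\,d\lambda.
\end{align*}
Clearly $|G_1|\lesssim1$.

Let $R\geq2$. Choose a Schwartz function $\varphi=\varphi(w)$ on $\R^{2n}$ with $|\varphi|\geq1$ on the unit ball and with $\widehat\varphi$ compactly supported. The first formula for $G_R$ shows that $\varphi G_R$ has Fourier support in $B_E(0,CR)$. By \eqref{EF} we may use \eqref{four} for $\mu$ with $K\approx R^{2n+2-s}$, and similarly at the larger frequencies $2^jR$. Plancherel's theorem in $u$ and the substitution $w\mapsto\frac12\lambda iw$ give
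\begin{align*}
\|\varphi G_R\|_2^2&=\iint|\varphi(w)b_R(\lambda)\widehat\mu(\tfrac12\lambda iw,-\lambda)|^2\,dw\,d\lambda\\
&\lesssim R^{-2n}\int_{\R^{2n+1}}(1+|\xi|/R)^{-2n-3}|\widehat\mu(\xi)|^2\,d\xi\lesssim R^{2-s}|\mu|.
\end{align*}
The second inequality of \eqref{four} now gives $\int|G_R|^2\,d\mu\lesssim R^{2(n+2-s)}|\mu|$. Hence $\int|G_R|\,d\mu\lesssim R^{n+2-s}|\mu|$. As $n+2-s<1-\beta$ and $1-\beta\geq0$, the sum over $R$ is $\lesssim h^{\beta-1}|\mu|$.
\end{proof}

Both main theorems will be derived from an estimate for
$$J_\mu(\delta)=\iint_{\{|\tau|\leq\delta\}}(\delta+|\zeta|)^{-k}\,d\mu(p)\,d\mu(q).$$

\begin{lem}\label{J}
Let $0<\sigma<s$ and $\sigma\leq k+2$. For $\mu\in\cF_s$ and $0<\delta\leq1$,
$$J_\mu(\delta)\lesssim\delta^{\sigma-k-1}|\mu|.$$
\end{lem}

\begin{proof}
Put $\beta=\sigma-k-1$ and $N(r)=\mu\times\mu(\{|\zeta|\leq r,|\tau|\leq\delta\})$. Then $J_\mu(\delta)\lesssim\sum_rr^{-k}N(r)$, where $r=2^j\delta\leq4$, $j\geq0$. So it is enough to show that
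\begin{equation}\label{Nr}
r^{-k}N(r)\lesssim r^{s-\sigma}\delta^\beta|\mu|.
\end{equation}

If $r^2\leq\delta$, then by \eqref{box},
$$r^{-k}N(r)\lesssim r^{s-\sigma}\,\delta r^{\sigma-k-2}|\mu|.$$
This gives \eqref{Nr} because $r\geq\delta$ and $\sigma\leq k+2$.

If $r^2>\delta$, the pairs counted by $N(r)$ satisfy $d(p,q)\leq3r$. Let $B_j=B(a_j,6r)$ be a $3r$-cover and let $\mu_j=\mu_{a_j,6r}$. The map $T_{a_j,6r}$ divides $\tau$ by $36r^2$. Since $k\geq n$, we have $\beta<s-n-1$, and also $\beta\leq1$. Lemma \ref{slab} and the bounded overlap therefore give
\begin{align*}
N(r)&\lesssim r^{2s}\sum_j\mu_j\times\mu_j(\{|\tau|\leq\delta/(36r^2)\})\\
&\lesssim r^{2s}(\delta/r^2)^\beta\sum_jr^{-s}\mu(B_j)\lesssim r^{s-2\beta}\delta^\beta|\mu|.
\end{align*}
As $s-k-2\beta=(s-\sigma)+(k+2-\sigma)\geq s-\sigma$, this proves \eqref{Nr}.
\end{proof}

\begin{thm}\label{L2}
Let $s>k+2$ and $\mu\in\cF_s$. Then $P_{V\sharp}\mu\ll\cL^{k+1}$ for $\gamma$ almost all $V$, and
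$$\int\|P_{V\sharp}\mu\|_2^2\,d\gamma(V)\lesssim|\mu|.$$
\end{thm}

\begin{proof}
Let $p,q\in B(0,1)$ with $|P_Vp-P_Vq|\leq\delta$. By \eqref{diff} and \eqref{eucl} we have $|\pi_{V^\perp}\zeta|\leq\delta$ and $|\tau_V|\lesssim\delta$, and hence $|\tau|\leq C\delta$. Since $U(n)$ acts transitively on $S^{2n-1}$,
$$\gamma(\{V:|\pi_{V^\perp}\zeta|\leq\delta\})\lesssim\delta^k(\delta+|\zeta|)^{-k}.$$
Fubini's theorem and Lemma \ref{J} with $\sigma=k+2$ then give, for small $\delta$,
$$\iint P_{V\sharp}\mu(B_E(v,\delta))\,dP_{V\sharp}\mu(v)\,d\gamma(V)\lesssim\delta^kJ_\mu(C\delta)\lesssim\delta^{k+1}|\mu|.$$
By Fatou's lemma the lower derivative of $P_{V\sharp}\mu$ with respect to $\cL^{k+1}$ has integral $\lesssim|\mu|$ with respect to $dP_{V\sharp}\mu\,d\gamma$. A measure whose lower derivative is finite almost everywhere with respect to the measure itself is absolutely continuous, and the derivative is its density, see \cite[Theorem 2.12]{M1}. Both claims follow.
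\end{proof}

\begin{proof}[Proof of Theorem \ref{sect}]
Put $s'=s-k-2$. We first prove the upper bound, for any $V$. Cover $A$ with balls $B_j$ of arbitrarily small radii $r_j$ so that $\sum_jr_j^s\lesssim\cH^s(A)$. By \eqref{ball},
$$\int\sum_{j:\,v\in P_V(B_j)}r_j^{s'}\,d\cL^{k+1}(v)\lesssim\cH^s(A).$$
The balls in the inner sum cover $A\cap v\V$. So by Fatou's lemma $\cH^{s'}(A\cap v\V)<\infty$ for $\cL^{k+1}$ almost all $v$.

The upper $s$-density of $A$ is finite $\cH^s$ almost everywhere, see \cite[2.10.19]{Fe}. Hence, up to a null set, $A$ is a countable union of compact sets $K$ such that, after a dilation, some positive multiple $\mu$ of $\cH^s|_K$ belongs to $\cF_s$. By Theorem \ref{L2}, $P_{V\sharp}\mu\ll\cL^{k+1}$ for almost all $V$. Thus both \eqref{s1} and \eqref{s2} follow once we show, for each such $\mu$ and each $0<\alpha<s'$, that for almost all $V$,
\begin{equation}\label{low}
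\dim K\cap v\V\geq\alpha\quad\text{for $P_{V\sharp}\mu$ almost all }v.
\end{equation}

For $l=0,1,\dots$ let $\{B_{l,j}\}_j$ be a $2^{-l}$-cover. We apply Theorem \ref{L2} to the blow-ups of $\mu$ in these balls. By \eqref{scal} and the bounded overlap,
$$\sum_j\int\|P_{V\sharp}(\mu|_{B_{l,j}})\|_2^2\,d\gamma(V)\lesssim2^{-ls'}\sum_j\mu(B_{l,j})\lesssim2^{-ls'}.$$
Therefore almost every $V$ satisfies
\begin{equation}\label{sum}
\sum_l2^{l\alpha}\sum_j\|P_{V\sharp}(\mu|_{B_{l,j}})\|_2^2<\infty.
\end{equation}

Fix such a $V$ with $P_{V\sharp}\mu\ll\cL^{k+1}$, and disintegrate $\mu=\int\mu_v\,d\cL^{k+1}(v)$, where $\mu_v$ is a finite measure on $K\cap v\V$. The density of $P_{V\sharp}(\mu|_B)$ at $v$ is $\mu_v(B)$. So by \eqref{sum}, for almost all $v$,
$$\iint d(p,q)^{-\alpha}\,d\mu_v(p)\,d\mu_v(q)\lesssim|\mu_v|^2+\sum_l2^{l\alpha}\sum_j\mu_v(B_{l,j})^2<\infty.$$
Since $\mu_v\neq0$ for $P_{V\sharp}\mu$ almost all $v$, this gives \eqref{low}.
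\end{proof}

\section{Dimension of vertical projections}\label{projections}

We now turn to \eqref{main}. The vertical side of a $\delta$-ball of $\V^\perp$ has length about $\delta^2$, instead of the length $\delta$ used in the proof of Theorem \ref{L2}. We need to show that this gains a factor $\delta$ after averaging over $V$.

Let $\mathcal O$ be the set of $(z,V)\in\C^n\times G$ such that $\pi_Vz\neq0$ and, if $m\geq2$, the vectors $\pi_Vz$ and $\pi_V(iz)$ are linearly independent over $\R$. This set is open. If $z\neq0$, then $(z,V)\in\mathcal O$ for almost all $V$, again by the transitivity of $U(n)$ on spheres.

\begin{lem}\label{trans}
Let $W\subset\C^n$ and $\cV\subset G$ be compact sets with $W\times\cV\subset\mathcal O$. There are $\e_0,C>0$ with the following property. For $z\in W$, $\zeta\in\C^n\setminus\{0\}$, $\tau\in\R$ and $\delta>0$, put
$$E=\{V\in\cV:|\tau+\omega(\pi_Vz,\zeta)|\leq\delta^2\}.$$
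\begin{itemize}
\item[(i)] If $\delta\leq\e_0|\zeta|$, then $\gamma(\{V\in E:|\pi_{V^\perp}\zeta|\leq\delta\})\leq C\delta^{k+1}|\zeta|^{-k}$.
\item[(ii)] If $n\geq2$, then $\gamma(E)\leq C\delta^2/|\zeta|$.
\end{itemize}
\end{lem}

\begin{proof}
We use the following consequence of the inverse function theorem. Let $f_\lambda$ be maps between two Riemannian manifolds, depending smoothly on $(\lambda,x)$. Suppose that $df_\lambda(x)$ is surjective for all $(\lambda,x)$ in a compact set $K$. Then the volume of $\{x:(\lambda,x)\in K,\ f_\lambda(x)\in Y\}$ is at most a constant times the volume of $Y$, uniformly in $\lambda$ and in the Borel set $Y$. Indeed, near each point of $K$ we can complete $f_\lambda$ to a chart whose Jacobian is bounded below, and finitely many such neighbourhoods cover $K$.

Let $V_0=\R^m\times\{0\}\subset\C^m\times\C^{n-m}$. The measure $\gamma$ is the image of the Haar measure of $U(n)$ under $g\mapsto g^{-1}V_0$.

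(i) For $w\in\C^n$ let $X(w),Y(w)\in\R^m$ be the real and imaginary parts of $(w_1,\dots,w_m)$. Let $N(w)\in\R^k$ consist of all the real coordinates of $w$ other than $X(w)$. With $V=g^{-1}V_0$ and $e=\zeta/|\zeta|$,
$$|\pi_{V^\perp}\zeta|=|\zeta||N(ge)|,\qquad\omega(\pi_Vz,\zeta)=|\zeta|\,X(gz)\cdot Y(ge).$$
There is $c>0$ such that, whenever $(z,V)\in W\times\cV$, we have $|X_j(gz)|\geq c$ for some $j\leq m$. We treat each $j$ separately. Let $f_{z,e}(g)\in\R^k$ be the vector $N(ge)$ with its coordinate $Y_j(ge)$ replaced by $X(gz)\cdot Y(ge)$.

Suppose that $N(ge)=0$. The map $g\mapsto ge$ is a submersion onto $S^{2n-1}$, and the tangent space of the sphere at $ge\in V_0$ contains $V_0^\perp$. So $g\mapsto N(ge)$ is a submersion into $\R^k$ at $g$. Since $Y(ge)=0$, the differential of $f_{z,e}$ at $g$ is the differential of this submersion followed by a linear map with determinant $X_j(gz)$. Thus it is surjective when $|X_j(gz)|\geq c$.

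By compactness there is $\e_0>0$ such that $df_{z,e}(g)$ is surjective whenever $z\in W$, $|e|=1$, $|X_j(gz)|\geq c$ and $|N(ge)|\leq\e_0$. The conditions in (i) confine $f_{z,e}(g)$ to a box with $k-1$ sides of length $2\delta/|\zeta|$ and one side of length $2\delta^2/|\zeta|$. This proves (i).

(ii) The map $f_z(V)=(2\pi_Vz-z)/|z|$ takes values in $S^{2n-1}$. We claim that it is a submersion at $V$ when $(z,V)\in\mathcal O$. We may assume that $V=V_0$ and $z=(x+iy,z')$ with $x,y\in\R^m$. Then $x\neq0$, and $x,y$ are linearly independent if $m\geq2$.

Let $S$ be a real symmetric $m\times m$ matrix and $M$ a complex $(n-m)\times m$ matrix. The map $H(a,b)=(iSa-M^*b,Ma)$ is skew-Hermitian, and
$$\frac{d}{dr}\Big|_{r=0}\pi_{e^{rH}V_0}z=H\pi_{V_0}z-\pi_{V_0}Hz=(Sy+\re M^*z'+iSx,\ Mx).$$
The component $(iSx,Mx)$ ranges over all of $V_0^\perp$. If we take $M=0$ and $Sx=0$, the derivative is $(Sy,0)$, and it ranges over the orthogonal complement of $x$ in $V_0$. So the rank is $k+m-1=2n-1$, as claimed.

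Finally,
$$\omega(\pi_Vz,\zeta)=\tfrac12\omega(z,\zeta)+\tfrac12|z|\,\omega(f_z(V),\zeta).$$
Hence $V\in E$ confines $f_z(V)$ to a slab of width $\lesssim\delta^2/|\zeta|$. For $n\geq2$ the surface measure of any slab on $S^{2n-1}$ is at most a constant times its width, and (ii) follows.
\end{proof}

Part (ii) is false for $n=1$ because of tangencies. As a substitute we use an estimate for the maps
$$L_\theta(x)=x_1\cos\theta+x_2\sin\theta+x_3,\qquad x\in\R^3.$$
The connection between such families and vertical projections was exploited in \cite{FO}. Estimates of the following kind are known from the theory of restricted projections, see \cite{KOV}, \cite{PYZ}, \cite{GGM} and \cite{H4}.

We derive the form we need from the cone decoupling theorem of Bourgain and Demeter, \cite[Theorem 1.2]{BD}, which reads as follows after rescaling. Let $R\geq 1$ and divide $[0,2\pi)$ into intervals $I$ of length about $R^{-1/2}$. If $\widehat{F_I}$ is supported in
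$$\{(\lambda\cos\theta,\lambda\sin\theta,\lambda+\eta):R\leq\lambda\leq2R,\ \theta\in I,\ |\eta|\leq1\},$$
then for every $\e>0$,
\begin{equation}\label{dec}
\Big\|\sum_IF_I\Big\|_6\lesssim R^\e\Big(\sum_I\|F_I\|_6^2\Big)^{1/2}.
\end{equation}

\begin{lem}\label{cone}
Let $0<\delta<1$ and let $\nu$ be a measure on the Euclidean unit ball of $\R^3$ with $\nu(B_E(x,r))\leq r$ for all $x$ and $\delta\leq r\leq1$. Then for every $\e>0$,
$$\int_0^{2\pi}\!\!\int\big(\delta^{-1}\nu(\{y:|L_\theta(y-x)|\leq\delta\})\big)^{1/5}\,d\nu(x)\,d\theta\lesssim\delta^{-\e}|\nu|,$$
with a constant depending only on $\e$.
\end{lem}

\begin{proof}
Let $\psi\geq0$ be an even Schwartz function such that $\psi\geq1$ on $[-2,2]$ and $\widehat\psi$ has compact support. Put $\psi_\delta=\delta^{-1}\psi(\cdot/\delta)$ and $h_\theta=(L_{\theta\sharp}\nu)*\psi_\delta$. The expression in the large brackets is at most $h_\theta(v)$ whenever $|v-L_\theta x|\leq\delta$. Averaging over these $v$ and integrating in $x$, we see that the left hand side is at most $\iint h_\theta^{6/5}\,dv\,d\theta$. By duality and H\"older's inequality it suffices to prove that
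\begin{equation}\label{dual}
\Big\|\int_0^{2\pi}(g_\theta*\psi_\delta)(L_\theta x)\,d\theta\Big\|_{L^6(\nu)}\lesssim\delta^{-\e}\|g\|_6
\end{equation}
for bounded, compactly supported functions $g(\theta,v)=g_\theta(v)$.

By a smooth partition of unity, $\psi_\delta$ is a sum of $\lesssim\log(2/\delta)$ kernels $K$ with $\|K\|_1\lesssim1$. For one of them $\widehat K$ is supported in $[-2,2]$. For each of the others it is supported in $[R,2R]$ or $[-2R,-R]$, where $1\leq R\lesssim1/\delta$. The first kernel is harmless, since $|g_\theta*K|\lesssim\|g_\theta\|_6$. By symmetry it remains to consider the case $[R,2R]$.

Take a Schwartz function $\varphi$ on $\R$ with $|\varphi|\geq1$ on $[-1,1]$ and $\spt\widehat\varphi\subset[-1,1]$, and put
$$F_I(x)=\varphi(x_3)\int_I(g_\theta*K)(L_\theta x)\,d\theta,\qquad F=\sum_IF_I.$$
These functions have the Fourier supports required in \eqref{dec}. Obviously $\|F_I\|_\infty\lesssim R^{-1/2}\|g\|_\infty$. For fixed $x_3$, Plancherel's theorem in $(x_1,x_2)$, written in polar coordinates, gives
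$$\iint|F_I|^2\,dx_1\,dx_2=|\varphi(x_3)|^2\int_I\int|\widehat{g_\theta}(\lambda)\widehat K(\lambda)|^2\lambda^{-1}\,d\lambda\,d\theta.$$
So $\sum_I\|F_I\|_2^2\lesssim R^{-1}\|g\|_2^2$. By interpolation, $(\sum_I\|F_I\|_6^6)^{1/6}\lesssim R^{-1/2}\|g\|_6$.

There are about $R^{1/2}$ intervals $I$. Thus \eqref{dec} and H\"older's inequality yield $\|F\|_6\lesssim R^{\e+1/6-1/2}\|g\|_6$. Since $\nu(B_E(x,1/R))\lesssim1/R$, the second inequality of \eqref{four} gives
$$\|F\|_{L^6(\nu)}\lesssim R^{1/3}\|F\|_6\lesssim R^\e\|g\|_6.$$
As $\e$ is arbitrary, summing over the kernels proves \eqref{dual}.
\end{proof}

Let $Z=\{0\}\times\R$ be the centre of $\Hn$. From now on the implicit constants may depend on $\mu$.

\begin{prop}\label{key}
Let $s>0$ and let $\mu$ be a finite Borel measure whose support lies in $B(0,1)$ but not in $Z$. Suppose that $\mu$ satisfies \eqref{EF} and that, for every $0<\sigma<s$,
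\begin{equation}\label{Jhyp}
J_\mu(\delta)\lesssim\delta^{\sigma-k-1},\qquad0<\delta\leq1.
\end{equation}
Then $\dim P_V(\spt\mu)\geq s$ for $\gamma$ almost all $V$.
\end{prop}

\begin{proof}
Choose $(z_0,t_0)\in\spt\mu$ with $z_0\neq0$. Almost every $V$ has a compact neighbourhood $\cV$ for which $W\times\cV\subset\mathcal O$ for some closed Euclidean ball $W$ centred at $z_0$. Countably many of these neighbourhoods cover almost all of $G$, so it is enough to consider $V$ in one of them. We replace $\mu$ by its restriction to $W\times\R$, which is non-zero and satisfies the same hypotheses. Then $z_*\in W$ and $|z_*|\leq1$ for all $p,q\in\spt\mu$, and we can use Lemma \ref{trans} with $z_*$ in place of $z$.

Let $\delta>0$ be small. If $d(P_Vp,P_Vq)\leq\delta$, then by \eqref{diff},
\begin{equation}\label{close}
|\pi_{V^\perp}\zeta|\leq\delta,\qquad|\tau_V|\leq\delta^2,\qquad|\tau|\leq\delta^2+\min\{\delta,|\zeta|\}.
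\end{equation}
We write
$$P_{V\sharp}\mu(B(P_Vp,\delta))=\Phi_1(p,V)+\Phi_2(p,V),$$
where $\Phi_1$ is the measure of the relevant points $q$ with $\e_0|\zeta|\geq\delta$, and $\Phi_2$ is the measure of the others. Let $0<\sigma<s$. By \eqref{close}, Lemma \ref{trans}(i) and \eqref{Jhyp},
\begin{equation}\label{far}
\int_\cV\int\Phi_1\,d\mu\,d\gamma\lesssim\delta^{k+1}J_\mu(2\delta)\lesssim\delta^\sigma.
\end{equation}

Next we show that for every $\e>0$,
\begin{equation}\label{near}
\int_\cV\int(\delta^{-s}\Phi_2)^{1/5}\,d\mu\,d\gamma\lesssim\delta^{-\e}.
\end{equation}
By \eqref{close} and \eqref{eucl}, the points $q$ counted in $\Phi_2$ satisfy
\begin{equation}\label{nearE}
|p-q|\lesssim\delta^2+|\zeta|\lesssim\delta.
\end{equation}
At these scales $\mu$ behaves like a one-dimensional measure:
\begin{equation}\label{one}
\mu(B_E(p,r))\lesssim r\delta^{s-2}\qquad\text{for }\delta^2\leq r\lesssim\delta.
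\end{equation}
This follows from the bound $r^{s/2}$ in \eqref{EF} if $s\leq2$, and from the bound $r^{s-1}$ if $s\geq2$.

Suppose first that $n\geq2$. By Lemma \ref{trans}(ii) and \eqref{nearE}, the set of $V\in\cV$ for which $q$ is counted in $\Phi_2(p,V)$ has measure
$$\lesssim\frac{\delta^2}{\delta^2+|\zeta|}\lesssim\frac{\delta^2}{\delta^2+|p-q|}.$$
Integrating in $q$ and using \eqref{one} on dyadic annuli, we get
$$\int_\cV\Phi_2(p,V)\,d\gamma(V)\lesssim\delta^s\log(1/\delta).$$
Now \eqref{near} follows from H\"older's inequality.

Let then $n=1$, so that $V=V_\theta=\R e^{i\theta}$ with $0\leq\theta<\pi$. The last coordinate of $P_{V_\theta}(z,t)$ is
$$t+\tfrac14\im(z^2e^{-2i\theta})=L_{2\theta}(\Psi(z,t)),\qquad\Psi(z,t)=(\tfrac14\im z^2,-\tfrac14\re z^2,t).$$
The group $\V^\perp$ is commutative, so $\tau_V=L_{2\theta}(\Psi p-\Psi q)$. Since $W$ is a compact convex set not containing $0$, the map $\Psi$ is bi-Lipschitz on $W\times\R$ in the Euclidean metric. Hence $\tilde\mu=\Psi_\sharp\mu$ also satisfies \eqref{one}. By \eqref{nearE} there is $C\geq1$ such that, with $\rho=C\delta$,
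$$\Phi_2(p,V_\theta)\leq\tilde\mu(\{y\in B_E(\Psi p,\rho):|L_{2\theta}(y-\Psi p)|\leq\delta^2\}).$$

Cover $\R^3$ with balls $B_E(a_j,\rho)$ so that the balls $B_j=B_E(a_j,2\rho)$ have bounded overlap. Let $\nu_j$ be the image of $c\delta^{1-s}\tilde\mu|_{B_j}$ under $y\mapsto(y-a_j)/(2\rho)$. If $c>0$ is small enough, independently of $j$ and $\delta$, then \eqref{one} shows that $\nu_j$ satisfies the hypothesis of Lemma \ref{cone}. The rescaling turns the bound $\delta^2$ into $\delta^2/(2\rho)\leq\delta$. Therefore the left hand side of \eqref{near} is
\begin{align*}
&\lesssim\delta^{s-1}\sum_j\int_0^{2\pi}\!\!\int\big(\delta^{-1}\nu_j(\{y:|L_\theta(y-x)|\leq\delta\})\big)^{1/5}\,d\nu_j(x)\,d\theta\\
&\lesssim\delta^{s-1-\e}\sum_j|\nu_j|\lesssim\delta^{-\e}\sum_j\tilde\mu(B_j)\lesssim\delta^{-\e}.
\end{align*}
This proves \eqref{near} for $n=1$.

Let $0<\alpha<\sigma$. Combining \eqref{far}, H\"older's inequality and \eqref{near} with $\e=(s-\sigma)/5$, we obtain
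$$\int_\cV\int\big(\delta^{-\alpha}P_{V\sharp}\mu(B(v,\delta))\big)^{1/5}\,dP_{V\sharp}\mu(v)\,d\gamma(V)\lesssim\delta^{(\sigma-\alpha)/5}.$$
This is summable over $\delta=2^{-l}$. So for almost all $V\in\cV$,
$$\lim_{\delta\to0}\delta^{-\alpha}P_{V\sharp}\mu(B(v,\delta))=0\quad\text{for $P_{V\sharp}\mu$ almost all }v.$$
The mass distribution principle gives $\dim P_V(\spt\mu)\geq\alpha$. To finish, let $\alpha$ and $\sigma$ tend to $s$ along sequences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
The positive measure statement follows from Frostman's lemma and Theorem \ref{L2}.

For \eqref{main}, let $0<s<\min\{\dim A,k+2\}$. We may assume that there is a non-zero $\mu\in\cF_s$ with $\spt\mu\subset A$. If $\spt\mu\subset Z$, then $\dim P_V(A)\geq s$ for all $V$, because $P_V$ is the identity on $Z$. Otherwise Proposition \ref{key} applies, by \eqref{EF} and Lemma \ref{J}, and gives $\dim P_V(A)\geq s$ for almost all $V$. Letting $s$ increase along a sequence, we get \eqref{main}.
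\end{proof}

Vertical projections are not Lipschitz maps for the metric $d$, and they can increase dimension. The next theorem determines the generic increase for sets that are not too large. For $n=1$ it is essentially contained in \cite{FO}.

\begin{thm}\label{exact}
Let $A\subset\Hn\setminus Z$ be a Borel set with $\dim_EA\leq2n-m$. Then for $\gamma$ almost all $V\in G$,
$$\dim P_V(A)=\min\{2\dim_EA,\ \dim_EA+1\}.$$
\end{thm}

\begin{proof}
The coverings used for \eqref{EF} show that $\dim Y\leq\min\{2\dim_EY,\dim_EY+1\}$ for all $Y\subset\Hn$. This is one half of the dimension comparison theorem, see \cite{BTW}. Since $P_V$ is locally Lipschitz in the Euclidean metric, the upper bound holds for every $V$.

For the lower bound let $0<\alpha<\dim_EA$ and $s=\min\{2\alpha,\alpha+1\}$. After a dilation, the Euclidean Frostman lemma gives a non-zero measure $\mu$ with $\spt\mu\subset A\cap B(0,1)$ and $\mu(B_E(p,r))\leq r^\alpha$. Then \eqref{EF} holds. By \eqref{eucl}, and because $\alpha<k$,
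$$J_\mu(\delta)\lesssim\iint(\delta+|p-q|)^{-k}\,d\mu(p)\,d\mu(q)\lesssim\delta^{\alpha-k}\leq\delta^{s-k-1}.$$
So Proposition \ref{key} gives $\dim P_V(A)\geq s$ for almost all $V$. Now let $\alpha\to\dim_EA$.
\end{proof}

\section{Some comments}\label{comments}

The bound \eqref{main} cannot be improved. Subsets of $Z$ are fixed by every $P_V$, and they have all dimensions up to $2$. For larger dimensions take $A=F\times[0,1]$, where $F\subset\C^n$ is compact with $\dim_EF\leq k$. Then $\dim A=\dim_EF+2$, and $P_V(A)$ lies in the set $\pi_{V^\perp}(F)\times\R$, whose dimension is at most $\dim_EF+2$. Also, \eqref{ball} shows that all the projections have measure zero when $\cH^{k+2}(A)=0$. So the threshold for positive measure is optimal, too.

Decoupling was needed only for $n=1$, and there only for pairs of points at Euclidean distance $\lesssim\delta$. Theorems \ref{sect} and \ref{L2}, and all the results for $n\geq2$, use no Fourier analysis beyond Plancherel's theorem.

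We have not estimated the dimension of the exceptional set of $V$ in any of the theorems. The proofs of Lemma \ref{trans} and Theorem \ref{L2} rely on the smoothness of $\gamma$, and it would be interesting to know what remains true for Frostman measures on $G$.

\end{document}
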